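# Wigner integrals over convex sets: the weak Flandrin conjecture and the ellipsoid conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that integrals of the Wigner distribution over convex subsets of the phase plane are bounded by an absolute constant, as conjectured by Lerner. The corresponding Weyl operators are uniformly bounded on every $L^p$, $1<p<\infty$. We show that the $L^2$ statement is false in $\mathbb R^{2n}$ for every $n\ge4$. We also prove Lerner's conjecture on ellipsoids in all dimensions, with the sharp constant and all extremizers.

## 1. Introduction

The Wigner distribution of $f,g\in\mathcal S(\mathbb R^n)$ is
$$W(f,g)(x,\xi)=(2\pi)^{-n}\int f(x+\tfrac u2)\,\overline{g(x-\tfrac u2)}\,e^{-iu\cdot\xi}\,du .$$
The Weyl operator of a symbol $a$ is defined by $\langle a^wf,g\rangle=\int a\,W(f,g)$. For measurable $K\subset\mathbb R^{2n}$,
$$\|\mathbf 1_K^w\|_{L^2\to L^2}=\sup_{\|f\|_2=1}\Big|\int_K W(f,f)\Big| .$$
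Since $W(f,f)$ need not be positive, this quantity can exceed $1$, and it can be infinite.

### Previous results

Flandrin [5] proved that a Gaussian maximizes the integral over a disc, and conjectured that $\int_KW(f,f)\le\|f\|_2^2$ for every convex $K$. Lieb and Ostrover [9] extended the disc theorem to Euclidean balls. Delourme, Duyckaerts and Lerner [4] disproved Flandrin's conjecture for a square. The violation is small: for the quarter-plane the best constant is about $1.0077$ (see Wood and Bracken [13] and Lerner [8]). Two problems remained.

**The weak Flandrin conjecture** asserts that $\int_KW(f,f)\le C\|f\|_2^2$ with $C$ independent of the convex set $K$. Lerner poses it for the plane in [8, Foreword and Chapter 8]. Bennett, Gutiérrez, Nakamura and Oliveira [1, §10] state it in all dimensions and relate it to the Mizohata–Takeuchi problem. To my knowledge, the best general bounds in the plane were:

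* $C\sqrt N$ for convex polygons with $N$ sides [8, Chapter 7];
* $C_\varepsilon|K|^\varepsilon$ for arbitrary convex sets [1, §10].

**The ellipsoid conjecture** [8, Conjecture 8.1.1] asserts that $\mathbf 1_E^w\le\mathrm{Id}$ for every ellipsoid $E\subset\mathbb R^{2n}$. There is a companion conjecture for paraboloids [8, §8.1]. The results of [5, 9] cover only symplectic images of balls.

### New results

**Theorem 1.** *For each $1<p<\infty$ there is a constant $C_p$ such that, for every convex $K\subset\mathbb R^2$ and all $f,g\in\mathcal S(\mathbb R)$,*
$$\Big|\int_KW(f,g)\Big|\le C_p\|f\|_p\|g\|_{p'},\qquad \tfrac1p+\tfrac1{p'}=1 .$$

The case $p=2$ proves Lerner's planar conjecture.

By Williamson's theorem, every solid ellipsoid has the form
$$E=\chi\Big(\Big\{\sum_j b_j(x_j^2+\xi_j^2)\le1\Big\}\Big),$$
with $b_j>0$ and $\chi$ affine symplectic. Let $g_E$ be the normalized Gaussian, unique up to a phase, whose Wigner distribution is $\pi^{-n}e^{-|\chi^{-1}z|^2}$.

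**Theorem 2.** *For every $n$, every ellipsoid $E\subset\mathbb R^{2n}$ and every $f\in L^2(\mathbb R^n)$,*
$$\Big|\int_EW(f,f)\Big|\le\|f\|_2^2\int_EW(g_E,g_E),$$
*with equality exactly when $f\in\mathbb Cg_E$. In particular $\|\mathbf 1_E^w\|<1$. Moreover $\|\mathbf 1^w_{\{Q<0\}}\|\le1$ for every convex quadratic polynomial $Q$, which includes all convex paraboloids.*

Very small convex perturbations of a large ball behave quite differently. Write $B_R$ for the centred ball of radius $R$.

**Theorem 3.** *Let $n\ge4$. There is $c_n>0$ such that, for arbitrarily large $R$, there exist a convex body $K$ with*
$$B_{R-R^{-3}}\subset K\subset B_{R+R^{-3}}\subset\mathbb R^{2n}$$
*and Schwartz functions $f_\pm$ with $\|f_\pm\|_2=1$ and*
$$\pm\int_KW(f_\pm,f_\pm)\ge c_nR^{\,n-7/2}.$$

Thus the weak Flandrin conjecture is true for $n=1$ and false for $n\ge4$. The cases $n=2,3$ are not decided here.

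### Method

The proof of Theorem 1 has a parallel in an idea of Cappiello, Schulz and Wahlberg [3]. They show that a Fourier integral operator with quadratic phase factors into a pseudodifferential operator and a metaplectic operator, so that its kernel is concentrated in phase space along the graph of a symplectic map.

A similar structure appears locally along $\partial K$. Away from the diagonal, we cut the kernel of $\mathbf 1_K^w$ into maximal pieces on which the phase is quadratic up to a bounded error. Each piece is an average of cutoffs composed with metaplectic point reflections; see (6). Its output lies in phase space along a tangent ray of $K$. Convexity separates these rays, and this gives almost orthogonality. We need constants independent of the smoothness of $\partial K$, so we prove the localization estimate directly (Lemma 4). The initial splitting into a local part and an oscillatory part follows Ricci and Stein [10].

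Theorem 2 combines a metaplectic normal form with a determinant integral that goes back to Schur and de Bruijn [2]. Theorem 3 uses the polynomials of Ryll and Wojtaszczyk [11].

## 2. Standard facts

We identify $(x,\xi)$ with $z=x+i\xi\in\mathbb C^n$. The following facts can be found in [6].

Moyal's identity is
$$\|W(f,g)\|_2=(2\pi)^{-n/2}\|f\|_2\|g\|_2. \tag{1}$$
For each affine symplectic map $\chi$ there is a unitary operator $U_\chi$ with
$$W(U_\chi f,U_\chi g)=W(f,g)\circ\chi^{-1}. \tag{2}$$
For the normalized Hermite functions on $\mathbb R$ and $k\ge j$,
$$W(h_j,h_k)(z)=\overline{W(h_k,h_j)(z)}=\frac{(-1)^j}{\pi}\sqrt{\frac{j!}{k!}}\,(\sqrt2z)^{k-j}L_j^{(k-j)}(2|z|^2)\,e^{-|z|^2}, \tag{3}$$
where $L_j^{(k-j)}$ is the Laguerre polynomial. In $n$ dimensions, $W(h_\alpha,h_\beta)$ is the product of these expressions over the coordinates.

We also use Schur's test, the Cotlar–Stein lemma, and the $L^p$ bounds for the Hardy–Littlewood maximal operator $M$ and the maximally truncated Hilbert transform $H_*$; see [12].

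## 3. Proof of Theorem 1

Implicit constants in this section are absolute, or depend only on $p$.

### 3.1. Reduction to an oscillatory Hilbert transform

Since $W(f,g)$ is integrable, the inequality passes to almost everywhere limits of indicator functions. We may therefore assume that $K$ is a compact convex polygon. Let $I$ be its projection on the $x$-axis, and let $K_\pm=K\pm(\{0\}\times[0,\infty))$. Then
$$\mathbf 1_K=\mathbf 1_{K_+}+\mathbf 1_{K_-}-\mathbf 1_{I\times\mathbb R}.$$
The last symbol quantizes to multiplication by $\mathbf 1_I$. Replacing $f,g$ by $f(-\cdot),g(-\cdot)$ reflects phase space through the origin, so it suffices to treat $K_+$.

Extend the lower boundary of $K$ beyond $I$ with slopes $\pm1/\varepsilon$, mollify at scale $\varepsilon$, and add $\varepsilon x^2$. The indicators of the resulting epigraphs converge almost everywhere to $\mathbf 1_{K_+}$. So it suffices to treat sets $\{\xi>\phi(x)\}$, where $\phi$ is smooth and
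$$0<\inf\phi''\le\sup\phi''<\infty,$$
with bounds independent of $\phi$. By density we take $f,g\in C_c^\infty(\mathbb R)$.

The Fourier transform of the Heaviside function gives $\mathbf 1^w_{\{\xi>\phi(x)\}}=\frac12\mathrm{Id}+\frac i{2\pi}T$, where
$$Tf(x)=\mathrm{p.v.}\int\frac{e^{i\Psi(x,y)}}{x-y}f(y)\,dy,\qquad \Psi(x,y)=(x-y)\phi(m),\quad m=\frac{x+y}2 .$$
We must bound $T$ on $L^p$.

### 3.2. The decomposition

Let $d\nu=\phi''\,dx$. Dyadic intervals are half-open, and $cJ$ denotes the concentric dilate of $J$. For $t\in2^{\mathbb Z}$, let $\mathcal J_t$ be the family of maximal dyadic intervals $J$ satisfying
$$t\,|J|\,\nu(5J)\le1. \tag{4}$$
Condition (4) passes to dyadic subintervals, and $\mathcal J_t$ is a locally finite partition of $\mathbb R$. Let $\ell_t(m)$ be the length of its member containing $m$. Then $\ell_t(m)$ is nonincreasing in $t$.

The parent $\widehat J$ of $J\in\mathcal J_t$ violates (4), and $5\widehat J\subset11J$. Hence
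$$\nu(11J)>\frac1{2t|J|}\qquad(J\in\mathcal J_t). \tag{5}$$

Let $\rho(m)$ be the length of the largest dyadic interval $I\ni m$ with $|I|^2\nu(5I)\le1$. Then $\ell_t(m)\ge t$ if and only if $t\le\rho(m)$.

Let $T_0$ be the part of $T$ where $|x-y|<2\rho(m)$. At any other point $(x,y)$, choose $t\in2^{\mathbb Z}$ with $t\le|x-y|<2t$. Then $t>\rho(m)$, so $\ell_t(m)=2^{-s}t$ for some integer $s\ge1$.

Let $T_{J,t}$ be the operator with kernel
$$k_{J,t}(x,y)=\mathbf 1_J(m)\,\mathbf 1_{[t,2t)}(x-y)\,\frac{e^{i\Psi(x,y)}}{x-y},$$
and put
$$S_{s,t}=\sum_{J\in\mathcal J_t,\ |J|=2^{-s}t}T_{J,t},\qquad S_s=\sum_{t\in2^{\mathbb Z}}S_{s,t}.$$
Since $\Psi(y,x)=-\Psi(x,y)$, we have
$$T=T_0+\sum_{s\ge1}(S_s-S_s^*).$$
Because $\inf\rho>0$, only finitely many $T_{J,t}$ contribute when this identity is tested against $f,g\in C_c^\infty$.

The substitution $y=2m-x$ gives the representation mentioned in the introduction:
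$$T_{J,t}f(x)=\int_J\frac{\mathbf 1_{[t/2,t)}(x-m)}{x-m}\,(\sigma_mf)(x)\,dm,\qquad \sigma_mf(x)=e^{2i(x-m)\phi(m)}f(2m-x). \tag{6}$$
Here $\sigma_m$ is the operator $U_\chi$ for the reflection $\chi$ through the boundary point $(m,\phi(m))$. Also,
$$\partial_x\Psi(x,y)=\phi(m)+(x-m)\phi'(m), \tag{7}$$
so $(x,\partial_x\Psi)$ lies on the tangent line at that point.

### 3.3. The local part

We first show that
$$|v-w|\le\rho(w)\quad\Longrightarrow\quad\rho(v)\ge\rho(w)/2 .$$
Let $I\ni w$ be dyadic of length $\rho(w)$, and let $I'\ni v$ be dyadic of half that length. Then $I'\subset3I$, so $5I'\subset5I$ and $|I'|^2\nu(5I')\le1$, as required.

Applying this twice gives
$$|x-y|<\rho(x)\ \Longrightarrow\ |x-y|<2\rho(m)\ \Longrightarrow\ |x-y|<4\rho(x).$$
Thus, up to an error $O(Mf(x))$, $T_0f(x)$ is the integral over $|x-y|<\rho(x)$.

Let $\Phi'=\phi$. In the region $|x-y|<\rho(x)$ we have $\rho(m)\ge\rho(x)/2$, and the interval between $x$ and $y$ has $\nu$-measure at most $\rho(m)^{-2}$. Therefore
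$$|\Phi(x)-\Phi(y)-\Psi(x,y)|=\Big|\int_y^x\big(\phi(v)-\phi(m)-(v-m)\phi'(m)\big)dv\Big|\le\frac{4|x-y|^2}{\rho(x)^2}.$$
Replacing $\Psi$ by $\Phi(x)-\Phi(y)$ thus costs another $O(Mf(x))$. We obtain
$$|T_0f|\lesssim H_*(e^{-i\Phi}f)+Mf,$$
so $\|T_0\|_{L^p\to L^p}\lesssim1$.

### 3.4. Interaction of two pieces

Fix $s\ge1$ and write $a=2^{-s}$. Let $t'\le t$, and let $J\in\mathcal J_t$ and $J'\in\mathcal J_{t'}$ have lengths $\ell=at$ and $\ell'=at'$. If they share a point $m$, then $\ell'=\ell_{t'}(m)\ge\ell_t(m)=\ell$. Hence they are disjoint unless $(J,t)=(J',t')$.

Let $G$ be the interval between $J$ and $J'$, taken to be empty if they coincide or are adjacent. Put
$$D(J,J')=t'\ell'\nu(G).$$

**Lemma 4.** *The kernel $N_{J,J'}$ of $T_{J,t}^*T_{J',t'}$ satisfies*
$$|N_{J,J'}(y,y')|\lesssim\frac{a}{t\,(1+D(J,J'))}.$$

*Proof.* Write $D=D(J,J')$, $m=(x+y)/2$ and $m'=(x+y')/2$. Then
$$N_{J,J'}(y,y')=\int_X\frac{e^{ih(x)}\,dx}{(x-y)(x-y')},\qquad h(x)=\Psi(x,y')-\Psi(x,y),$$
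where $X$ is the interval of those $x$ for which
$$m\in J,\qquad m'\in J',\qquad t\le x-y<2t,\qquad t'\le x-y'<2t'. \tag{8}$$
We have $|X|\le2\ell'$. The amplitude is positive, decreasing, and at most $1/(tt')$. This proves the lemma when $D\le1$.

Suppose $D>1$. By (7),
$$h'(x)=\int_m^{m'}(x-v)\phi''(v)\,dv .$$
For $v$ between $m$ and $m'$, (8) gives $x-v\ge t'/2$. Since $\phi''\ge0$,
$$|h'(x)|\ge\frac{t'}2|\phi'(m')-\phi'(m)|\ge\lambda,\qquad\lambda:=\frac D{2\ell'} . \tag{9}$$
Next,
$$h''(x)=\big(\phi'(m')-\phi'(m)\big)+\frac{x-y'}4\phi''(m')-\frac{x-y}4\phi''(m).$$
By (9), the first term has modulus at most $2|h'|/t'$. The other two terms have $L^1(X)$ norms at most $t'\nu(J')$ and $t\nu(J)$. By (4), both of these are at most $1/\ell'$. Thus
$$\int_X\frac{|h''|}{|h'|^2}\le\frac{4\ell'}{t'\lambda}+\frac2{\ell'\lambda^2}=\frac{4a}{\lambda}+\frac4{D\lambda}\le\frac8\lambda .$$
Integration by parts gives $|\int_{X'}e^{ih}|\le10/\lambda$ for every subinterval $X'\subset X$. Since the amplitude is monotone,
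$$|N_{J,J'}|\lesssim\frac1{tt'\lambda}=\frac{2a}{tD}.\qquad\square$$

**Lemma 5.** *If $t=2^qt'$ with $q\ge0$, then, in the $L^2$ operator norm,*
$$\|S_{s,t}^*S_{s,t'}\|+\|S_{s,t}S_{s,t'}^*\|\lesssim2^{-s}(s+q)\min\big(1,2^{(s-q)/2}\big).$$

*Proof.* Fix $J$. List the members of $\mathcal J_{t'}$ of length $\ell'$ that lie to the right of $J$ as $J'_1,J'_2,\dots$, from left to right. For $6\le i\le r-6$, the interval $11J_i'$ lies between $J$ and $J_r'$, up to endpoints. These dilated intervals overlap at most $11$ times. By (5),
$$D(J,J_r')\ge\frac{r-11}{22},\qquad\text{so}\qquad 1+D(J,J_r')\gtrsim r .$$
The same holds to the left of $J$.

If $N_{J,J'}(y,y')\ne0$, then (8) holds for some $x$, and $y,y',m,m'$ all lie in $(x-2t,x)$. Consequently, when either $y$ or $y'$ is fixed, only $O(1/a)$ intervals $J$ contribute. For each of them, only indices $r\lesssim t/\ell'=2^{s+q}$ contribute, together with possibly $J'=J$. Summing over the contributing pairs,
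$$\sum_{J,J'}\frac1{1+D(J,J')}\lesssim\frac{s+q}a. \tag{10}$$

Conditions (8) also imply
$$y-y'\in\{2(v-v'):v\in J,\ v'\in J'\},\qquad y'\in J'-[t'/2,t').$$
So for fixed $J,J',y'$, the variable $y$ ranges over a set of measure at most $4at$. For fixed $J,J',y$, the variable $y'$ ranges over a set of measure at most $\min(4at,t')$.

By Lemma 4 and (10), the kernel $N$ of $S_{s,t}^*S_{s,t'}$ therefore satisfies
$$\sup_{y'}\int|N|\,dy\lesssim a(s+q),\qquad\sup_y\int|N|\,dy'\lesssim a(s+q)\min(1,2^{s-q}).$$
Schur's test gives the bound for $S_{s,t}^*S_{s,t'}$.

Finally, $k_{J,t}(-y,-x)$ is the kernel $k_{-J,t}(x,y)$ built from the convex function $\phi(-\cdot)$. The dyadic grid is invariant under reflection, up to endpoints. Hence reflection and complex conjugation turn the family $S_{s,t}^*$ into the family $S_{s,t}$ for $\phi(-\cdot)$. The bound for $S_{s,t}S_{s,t'}^*$ follows. $\square$

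### 3.5. Summation

By Lemma 5 and the Cotlar–Stein lemma,
$$\|S_s\|_{L^2\to L^2}\lesssim\sum_{q\ge0}2^{-s/2}(s+q)^{1/2}\min\big(1,2^{(s-q)/4}\big)\lesssim s^{3/2}2^{-s/2}. \tag{11}$$
This is summable in $s$, which proves Theorem 1 for $p=2$.

For other $p$ we use Lacey's theorem [7]. It states that the bilinear maximal function
$$\mathcal M(f,g)(m)=\sup_{t>0}\frac1{2t}\int_{-t}^t|f(m-v)g(m+v)|\,dv$$
satisfies $\|\mathcal M(f,g)\|_1\le C_r\|f\|_r\|g\|_{r'}$ for $1<r<\infty$.

For fixed $s$ and $m$, at most one $t$ satisfies $\ell_t(m)=2^{-s}t$, because $\ell_t(m)$ is nonincreasing in $t$. So (6) gives
$$|\langle S_sf,g\rangle|\le4\|\mathcal M(f,g)\|_1 .$$
Thus $S_s$ and $S_s^*$ are bounded on every $L^r$, $1<r<\infty$, uniformly in $s$ and $\phi$. Interpolation with (11) bounds their $L^p$ norms by $C_p2^{-\eta_ps}$ for some $\eta_p>0$. Summing in $s$ completes the proof. $\blacksquare$

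## 4. Proof of Theorem 2

**Lemma 6.** *Let $N\ge1$ and $p_1,\dots,p_N>0$. Let $Y$ be the exponential polynomial determined by*
$$\int_0^\infty e^{-s\tau}Y(\tau)\,d\tau=\frac1s\prod_{i=1}^N\frac{p_i-s}{p_i+s}\qquad(s>0).$$
*Then $|Y|\le1$ on $(0,\infty)$, with strict inequality almost everywhere.*

*Proof.* The inversion integral, taken over a closed contour around the poles, shows that $Y(\tau)$ depends continuously on $p=(p_1,\dots,p_N)$. To prove $|Y|\le1$ we may therefore assume that the $p_i$ are distinct. Put
$$\Delta_N=\{0<x_1<\dots<x_N\},\qquad D_p(x)=\det\big(p_ie^{-p_ix_j}\big)_{i,j},\qquad Z(p)=\int_{\Delta_N}D_p(x)\,dx .$$
We need the classical identity (cf. [2])
$$Z(p)=\prod_{i<j}\frac{p_i-p_j}{p_i+p_j}. \tag{12}$$

Here is a proof. The case $N=1$ is clear. Substitute $x_j=x_1+y_j$ for $j\ge2$, integrate in $x_1$, and expand along the first column. This gives
$$\Big(\sum_i p_i\Big)Z(p)=\sum_i(-1)^{i-1}p_i\,Z(p_1,\dots,\widehat{p_i},\dots,p_N).$$
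The product in (12) satisfies the same recursion, because
$$\sum_ip_i\prod_{j\ne i}\frac{p_i+p_j}{p_i-p_j}=\sum_ip_i .$$
This last identity follows by summing the residues of $\prod_j\frac{w+p_j}{w-p_j}$. So (12) holds by induction.

By Rolle's theorem, a nontrivial real combination of $N$ distinct real exponentials has at most $N-1$ real zeros. Hence $D_p$ does not vanish on the connected set $\Delta_N$, and $D_p/Z(p)$ is a probability density there.

Now adjoin an $(N+1)$-st parameter $s>0$, distinct from the $p_i$, and expand the determinant along its last row. The term containing $se^{-sx_k}$ has sign $(-1)^{N+1-k}$, and $N+1-k$ is the number of remaining points larger than $x_k$. Renaming $x_k$ as $\tau$ and summing over $k$, we get
$$Z(p,s)=\int_{\Delta_N}D_p(x)\int_0^\infty se^{-s\tau}(-1)^{\#\{j:\,x_j>\tau\}}\,d\tau\,dx .$$
By (12), $Z(p,s)/Z(p)=\prod_i\frac{p_i-s}{p_i+s}$. Uniqueness of the Laplace transform gives
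$$Y(\tau)=\int_{\Delta_N}(-1)^{\#\{j:\,x_j>\tau\}}\,\frac{D_p(x)}{Z(p)}\,dx .$$
Thus $|Y|\le1$.

For arbitrary positive $p_i$, the function $Y$ is real analytic. It is not constant, since its Laplace transform has a pole at $-p_1$. So it takes the values $\pm1$ only on a discrete set. $\square$

*Proof of Theorem 2.* By (2), it suffices to consider
$$E_\tau=\Big\{\sum_jb_j|z_j|^2\le\tau\Big\},\qquad\tau>0,$$
for which $g_E=h_0$. By (3) and integration in the angles of the $z_j$, the bounded operator $\mathbf 1_{E_\tau}^w$ is diagonal in the Hermite basis. Its eigenvalues are $\lambda_\alpha(\tau)=\int_{E_\tau}W(h_\alpha,h_\alpha)$.

Using (3) and $\int_0^\infty e^{-cu}L_k(2u)\,du=(c-2)^kc^{-k-1}$, we find
$$\int_0^\infty e^{-s\tau}\lambda_\alpha(\tau)\,d\tau=\frac1s\int e^{-s\sum b_j|z_j|^2}W(h_\alpha,h_\alpha)\,dz=\Big[\prod_j\frac1{1+b_js}\Big]\Big[\frac1s\prod_j\Big(\frac{1-b_js}{1+b_js}\Big)^{\alpha_j}\Big].$$

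The first bracket is the Laplace transform of a convolution $\gamma$ of exponential probability densities, and $\gamma>0$ on $(0,\infty)$. Hence
$$0<\lambda_0(\tau)=\int_0^\tau\gamma<1.$$

For $\alpha\ne0$, the second bracket is the Laplace transform of the function $Y$ of Lemma 6, where the list $p$ contains $1/b_j$ repeated $\alpha_j$ times. Therefore
$$|\lambda_\alpha(\tau)|=\Big|\int_0^\tau Y(\tau-u)\gamma(u)\,du\Big|<\lambda_0(\tau).$$
Since $\int_{E_\tau}W(f,f)=\sum_\alpha\lambda_\alpha(\tau)|\langle f,h_\alpha\rangle|^2$, the inequality and its equality case follow.

If $Q$ is a convex quadratic polynomial, the sets $\{Q+\varepsilon|z|^2<0\}$ are open ellipsoids or empty. They increase to $\{Q<0\}$ as $\varepsilon\downarrow0$. Dominated convergence for Schwartz $f$ gives the last assertion. $\blacksquare$

## 5. Proof of Theorem 3

Constants in this section depend only on $n$. Let $\mathbb S$ be the unit sphere of $\mathbb C^n$, with surface measure $d\omega$. Ryll and Wojtaszczyk [11] proved that for every $d\ge1$ there is a homogeneous holomorphic polynomial $F$ of degree $d$ with
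$$\max_{\mathbb S}|F|=1,\qquad\int_{\mathbb S}|F|^2\,d\omega\ge\kappa_n, \tag{13}$$
where $\kappa_n>0$ is independent of $d$. Take $d$ large and put
$$R=\sqrt{d/2},\qquad\delta=\frac R{4d^2}=\frac1{16R^3},\qquad b=\operatorname{Re}F|_{\mathbb S},$$
$$K=\{r\omega:\ \omega\in\mathbb S,\ 0\le r\le R+\delta b(\omega)\},\qquad A=\mathbf 1_K^w .$$
The inclusions in Theorem 3 are clear.

**Step 1: $K$ is convex.** On any great circle, $b$ is a trigonometric polynomial of degree at most $d$, bounded by $1$. Bernstein's inequality gives $|b''|\le d^2$. So the polar curve $r(\theta)=R+\delta b(\theta)$ has $r\ge3R/4$ and $|r''|\le R/4$. Hence $r^2+2r'^2-rr''>0$, and this simple closed curve has positive curvature.

Thus every section of $K$ by a real two-dimensional linear subspace is convex. Any two points lie in such a subspace, so $K$ is convex.

**Step 2: a large off-diagonal entry.** By (3), $W(h_0,h_\alpha)$ is a positive multiple of $z^\alpha e^{-|z|^2}$. So there are a unit vector $g\in\operatorname{span}\{h_\alpha:|\alpha|=d\}$ and a number $c>0$ with
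$$W(h_0,g)(z)=cF(z)e^{-|z|^2}.$$
By (1), (13) and Stirling's formula,
$$c^{-2}\asymp\int_0^\infty r^{2d+2n-1}e^{-2r^2}dr=2^{-d-n-1}\Gamma(d+n)\asymp R^{2d+2n-1}e^{-2R^2}. \tag{14}$$

Invariance of $d\omega$ under $\omega\mapsto e^{i\theta}\omega$ gives $\int_{\mathbb S}F=\int_{\mathbb S}F^2=0$. In particular the ball $B_R$ contributes nothing to $\int_KW(h_0,g)$, and $\int_{\mathbb S}Fb=\frac12\int_{\mathbb S}|F|^2$.

The logarithmic derivative of $r^{d+2n-1}e^{-r^2}$ is $O(R)$ for $|r-R|\le\delta$. Therefore
$$\begin{aligned}\langle Ah_0,g\rangle&=c\int_{\mathbb S}F(\omega)\int_R^{R+\delta b(\omega)}r^{d+2n-1}e^{-r^2}\,dr\,d\omega\\&=c\,\delta\,R^{d+2n-1}e^{-R^2}\Big(\frac12\int_{\mathbb S}|F|^2\,d\omega+O(R^{-2})\Big).\end{aligned}$$
By (13) and (14), for large $d$,
$$|\langle Ah_0,g\rangle|\asymp\delta R^{n-1/2}\asymp R^{n-7/2}. \tag{15}$$

**Step 3: the diagonal entries are smaller.** Since $W(h_0,h_0)$ is a probability density, $0\le\langle Ah_0,h_0\rangle\le1$.

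Put $w=W(g,g)$. Differentiating the definition of $W$ gives
$$\partial_{x_j}w=2\operatorname{Re}W(\partial_jg,g),\qquad\partial_{\xi_j}w=2\operatorname{Im}W(x_jg,g).$$
Also $\|\nabla g\|_2^2+\|xg\|_2^2=2d+n$. By (1), $\|w\|_{H^1}\lesssim R$.

All Hermite components of $g$ have the same degree, so (3) gives $w(e^{i\theta}z)=w(z)$. On the other hand, $b(e^{i\pi/d}\omega)=-b(\omega)$. With $V(r,\omega)=r^{2n-1}w(r\omega)$, it follows that $\int_{\mathbb S}V(R,\omega)b(\omega)\,d\omega=0$. Hence
$$\int_Kw-\int_{B_R}w=\int_{\mathbb S}\int_R^{R+\delta b(\omega)}\big(V(r,\omega)-V(R,\omega)\big)\,dr\,d\omega .$$

The shell $\Sigma=\{R-\delta\le|z|\le R+\delta\}$ has volume comparable to $R^{2n-4}$. So the last expression has modulus at most
$$\delta\int_{\mathbb S}\int_{R-\delta}^{R+\delta}|\partial_rV|\,dr\,d\omega\lesssim\delta\int_\Sigma\big(|\nabla w|+|w|\big)\lesssim\delta\,|\Sigma|^{1/2}\|w\|_{H^1}\lesssim R^{n-4}.$$
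Theorem 2 gives $|\int_{B_R}w|\le1$. Since $n\ge4$, both $\langle Ah_0,h_0\rangle$ and $\langle Ag,g\rangle$ are $O(R^{n-4})$.

**Step 4: conclusion.** Choose $\theta$ so that $\langle Ah_0,e^{i\theta}g\rangle>0$, and set
$$f_\pm=\frac{h_0\pm e^{i\theta}g}{\sqrt2}.$$
These are Schwartz functions of norm one, because $g\perp h_0$. By Step 3,
$$\int_KW(f_\pm,f_\pm)=\pm|\langle Ah_0,g\rangle|+O(R^{n-4}).$$
Together with (15), this proves the theorem for all large $d$. $\blacksquare$
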